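# On the Titchmarsh divisor problem for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the groups of rational points on the reductions of an abelian variety of dimension $g$ over a number field. We prove a Brun–Titchmarsh inequality for their invariant factors and deduce that each of the first $\lceil g/2\rceil$ factors has the distribution predicted by the division fields. In particular, we solve the Titchmarsh divisor problem of Akbary and Ghioca for every abelian variety. No form of the Riemann hypothesis is used.

## 1. Introduction

This paper concerns the way in which the group of points of an abelian variety modulo a prime varies with the prime. Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $F$. For a prime $v$ of good reduction, with residue field $k_v$ of order $Nv$, write
$$A_v(k_v)\cong \mathbb Z/d_1(v)\oplus\dots\oplus\mathbb Z/d_{2g}(v),\qquad d_1(v)\mid d_2(v)\mid\dots\mid d_{2g}(v).$$
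Let $\delta_j(m)$ be the proportion of elements of $\mathrm{Gal}(F(A[m])/F)$ whose group of fixed points in $A[m]$ contains a copy of $(\mathbb Z/m)^{2g+1-j}$. Thus $\delta_1(m)=1/[F(A[m]):F]$. Put
$$\kappa_j:=2-\frac{2(j-1)}{g}.$$
Our main result, established in section 7, is as follows.

**Theorem A.** *Let $1\le j\le (g+1)/2$. Let $f:\mathbb N\to\mathbb C$ satisfy $f(n)=O(n^s)$ for some $0\le s<\kappa_j-1$, and write $f(n)=\sum_{m\mid n}h(m)$. Then*
$$\lim_{x\to\infty}\frac{\log x}{x}\sum_{Nv\le x}f(d_j(v))=\sum_{m=1}^\infty h(m)\,\delta_j(m),$$
*and the series converges absolutely. In particular:*

1. *If $\tau_A(v)$ is the number of $m\geq 1$ such that $v$ splits completely in $F(A[m])$, then*
$$\sum_{Nv\le x}\tau_A(v)\sim\Big(\sum_{m=1}^\infty\frac1{[F(A[m]):F]}\Big)\frac{x}{\log x}.$$
2. *If $\lfloor 3g/2\rfloor\le e<2g$, the primes $v$ for which $A_v(k_v)$ can be generated by $e$ elements have natural density $\sum_{m\ge1}\mu(m)\delta_{2g-e}(m)$.*

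For $j=1$ the growth condition reads $s<1$. Proposition 8.1 shows that it cannot be relaxed to $s=1$ in any dimension.

With $\mathbb G_m/\mathbb Q$ in place of $A$, the sum in (1) is essentially Titchmarsh's sum $\sum_{p\le x}\tau(p-1)$. The question for abelian varieties was raised by A. Akbary and D. Ghioca [AG]. They answered it under the Generalized Riemann Hypothesis (GRH) for abelian varieties over $\mathbb Q$ containing an elliptic curve, and unconditionally for elliptic curves with complex multiplication (CM). C. Virdol [Vi1], [Vi2] studied the first invariant factor in higher dimension, again under GRH.

For $g=1$, statement (2) is the cyclicity formula that J.-P. Serre [Se] derived from GRH; see [CS] for general number fields. M. R. Murty [Mur] removed GRH for CM curves, and A. C. Cojocaru [Co] replaced it by the absence of zeros in $\mathrm{Re}(s)>3/4$. Our concern is arbitrary dimension, where $A$ need have neither an elliptic factor nor extra endomorphisms. For $j\ge2$ we know of no earlier result that covers all abelian varieties, even under GRH.

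The difficulty lies in the large divisors $m$ of $d_j(v)$. Already $d_1(v)$ may be about as large as $\sqrt{Nv}$. Zero-free half-planes for Hecke $L$-functions have recently been announced [Li], but a half-plane $\mathrm{Re}(s)>\theta$ controls the sum of the Chebotarev error terms only for $m$ up to about $x^{1-\theta}$. This leads to the following question, a sharp form of which was asked for elliptic curves by E. Kowalski [Ko, Problem 3.21].

**Problem.** *Let $\pi_j(x;m)$ be the number of primes $v$ of good reduction with $Nv\le x$ and $m\mid d_j(v)$. Is there a bound $\pi_j(x;m)\le w(m)\,x/\log x$, valid for all $m$ and $x$, with $\sum_m w(m)<\infty$?*

The next theorem, proved in section 6, answers this affirmatively for $j\le(g+1)/2$.

**Theorem B.** *There is a constant $C$, depending only on $A/F$, such that for all $1\le j\le g$, all $m\ge1$ and all $x\ge2$,*
$$\pi_j(x;m)\le C\,\frac{\log 2m}{m^{\kappa_j}}\cdot\frac{x}{\log x}.$$

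The proof uses the power series $\sigma_m$ that describes division by $m$ in the formal group of $A$. If $A_v(k_v)$ contains a large subgroup of $A_v[m]$, then multiplication by $m$ and $1-\mathrm{Frob}_v$ factor through a common isogeny of large degree. It follows that, modulo $v$, the graph of $\sigma_m$ agrees to order $Nv$ with an algebraic variety of small degree. A matrix of Taylor coefficients, independent of $v$, therefore loses half of its rank modulo $v$ (Proposition 5.1). In characteristic zero the matrix has full rank (Proposition 4.3). The size of one nonzero minor then bounds the number of such $v$.

Several ingredients have a history. Padé approximation was applied to formal groups by D. and G. Chudnovsky [CC] in their approach to the isogeny theorem, which was developed by P. Graftieaux [Gr] and J.-B. Bost [Bo]. Interpolation determinants are due to M. Laurent [La], and their divisibility by primes underlies the method of D. R. Heath-Brown [HB]. For $\mathbb G_m$ the Taylor coefficients in question are the numbers $\binom{1/m}{n}$, and the argument resembles P. Erdős's elementary treatment of primes in progressions [Er]. The main external result we need is P. Philippon's zero estimate [Ph].

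## 2. Notation and general setup

The constants $c_1,c_2,\dots$ depend only on $A/F$ and on a projective embedding to be fixed in section 3. Sums over $v$ run over primes of good reduction.

We write $\equiv$ for numerical equivalence of line bundles, and use additive notation for their classes. If $\alpha,\beta$ are homomorphisms between two abelian varieties and $L$ is a line bundle on the target, the theorem of the cube [Mum, §6] gives
$$(\alpha+\beta)^*L+(\alpha-\beta)^*L\equiv2\alpha^*L+2\beta^*L,\qquad (m\alpha)^*L\equiv m^2\alpha^*L.\tag{2.1}$$
Pullbacks of ample bundles are nef, and intersection numbers of nef classes are nonnegative. Hence such a number does not decrease when a nef class is added to one of its factors. For an ample bundle $M$ on an abelian variety $B$ of dimension $g$ over any field we have [Mum, §16]
$$\dim H^0(B,M)=(M^g)/g!.\tag{2.2}$$

**Lemma 2.3.** *Let $1\le j\le g$ and $r:=2g+1-j$.*

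1. *We have $m\mid d_j(v)$ if and only if $A_v(k_v)$ contains a subgroup isomorphic to $(\mathbb Z/m)^r$.*
2. *If $m\mid d_j(v)$, then $v\nmid m$ and $m^{r/g}\le 4Nv$.*
3. *For fixed $m$ we have $\pi_j(x;m)\log x/x\to\delta_j(m)$ as $x\to\infty$.*

*Proof.* Part (1) follows from the structure theorem for finite abelian groups.

If $p$ is the characteristic of $k_v$, the $p$-torsion of $A_v(\overline{k_v})$ has rank at most $g<r$. So $m\mid d_j(v)$ forces $p\nmid m$. Weil's bound gives $m^r\le|A_v(k_v)|\le(\sqrt{Nv}+1)^{2g}\le(4Nv)^g$. This proves (2).

A prime $v\nmid m$ of good reduction is unramified in $F(A[m])$, and reduction identifies the fixed points of a Frobenius element on $A[m]$ with $A_v(k_v)[m]$; see [ST]. Hence (3) follows from (1) and the Chebotarev density theorem. ∎

## 3. Division in the formal group

Embed $A$ in $\mathbb P^N$ over $F$ and put $L:=\mathcal O(1)|_A$. Choose the coordinates so that the origin is $(1:0:\dots:0)$ and the functions $t_i:=X_i/X_0$, $1\le i\le g$, are local parameters there. Write $t=(t_1,\dots,t_g)$. Addition on $A$ is given near the origin by a formal group law
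$$\Phi(t,t')=t+t'+\dots\in F[[t,t']]^g.$$

**Lemma 3.1.** *After rescaling $X_1,\dots,X_g$, the coefficients of $\Phi$ lie in $\mathcal O_F$.*

*Proof.* This is Eisenstein's argument. Put $u=(t,t')$. Embed a small affine neighbourhood of the origin of $A\times A$ in an affine space with coordinates $(u,y)$, all vanishing at the origin, so that the components of $\Phi$ occur among those of $y$. Since $u$ is a system of local parameters, this neighbourhood satisfies equations $y=Q(u,y)$, where $Q$ is a vector of polynomials over $F$ with $Q(0,0)=0$ and $\partial Q/\partial y\,(0,0)=0$.

Let $c\in\mathbb N$ be a common denominator of the coefficients of $Q$. The substitution $u=c^2\tilde u$, $y=c\tilde y$ gives a system of the same shape with coefficients in $\mathcal O_F$. Solving it by iteration shows that $\tilde y$ has coefficients in $\mathcal O_F$ as a series in $\tilde u$. So if $\Phi_i$ is the homogeneous part of $\Phi$ of degree $i$, then $c^{2i}\Phi_i$ is integral.

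Replacing $t$ by $t/c^4$ replaces $\Phi_i$ by $c^{4i-4}\Phi_i$. This is integral for $i\ge2$, and $\Phi_1=t+t'$ is unchanged. ∎

We fix such coordinates. There is a finite set $S$ of primes such that, for $v\notin S$, the closure of $A$ in $\mathbb P^N$ over the local ring at $v$ is an abelian scheme, and $t$ is a system of local parameters at the origin of $A_v$. For such $v$ the formal group law of $A_v$ is $\Phi$ modulo $v$. We also write $L$ for $\mathcal O(1)|_{A_v}$; the number $(L^g)$ is the same on $A$ and on $A_v$.

Let $[m](t)=mt+\dots\in\mathcal O_F[[t]]^g$ be multiplication by $m$ in the formal group, and let $\sigma_m(t)\in F[[t]]^g$ be its inverse under composition. For multi-indices $a,b\in\mathbb Z_{\ge0}^g$ write
$$t^a\sigma_m(t)^b=\sum_\nu \gamma_m(\nu;a,b)\,t^\nu .$$

**Lemma 3.2.** *There is $c_1\ge1$ such that for all $m\geq 1$, all $\nu,a,b$ and every embedding $\iota:F\to\mathbb C$,*
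$$m^{2|\nu|}\gamma_m(\nu;a,b)\in\mathcal O_F,\qquad |\iota(\gamma_m(\nu;a,b))|\le c_1^{|\nu|}.$$

*Proof.* The series $m^{-2}[m](mt)$ has coefficients in $\mathcal O_F$ and linear part $t$. Its inverse is $m^{-1}\sigma_m(m^2t)$, which therefore also has coefficients in $\mathcal O_F$. Hence $(m^2t)^a\sigma_m(m^2t)^b\in\mathcal O_F[[t]]$, which is the first assertion.

Fix $\iota$. Let $\mathcal E(z)=z+\dots$ be the exponential map of $A(\mathbb C)$ written in the coordinates $t$, and let $\lambda$ be its local inverse. Then
$$\sigma_m(t)=\mathcal E(\lambda(t)/m).$$
Choose a polydisc $D$ centred at $0$ on which the components of $\mathcal E$ are holomorphic and bounded by $1$. Choose $0<\rho\le1$ such that $\lambda$ is holomorphic near the closed polydisc of radius $\rho$ and maps it into $D$. Since $m^{-1}D\subset D$, we have $|t^a\sigma_m(t)^b|\le1$ on that closed polydisc, for all $m,a,b$. Cauchy's inequality bounds the coefficient of $t^\nu$ by $\rho^{-|\nu|}$. There are finitely many $\iota$, so the lemma follows. ∎

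For integers $n_1,n_2\ge1$ and a field $K$, let $V_K(n_1,n_2)$ be the space of polynomials $P(t,t')$ over $K$ of total degree at most $n_1$ in $t$ and at most $n_2$ in $t'$. Its dimension $U=\binom{n_1+g}{g}\binom{n_2+g}{g}$ satisfies
$$\frac{(n_1n_2)^g}{(g!)^2}\le U\le(4n_1n_2)^g.\tag{3.3}$$
We write $\widetilde P$ for the bihomogeneous form of bidegree $(n_1,n_2)$ on $\mathbb P^N\times\mathbb P^N$ attached to $P$.

For an integer $T\ge1$ define the matrix
$$\mathcal M(m,n_1,n_2,T):=\big(m^{2|\nu|}\gamma_m(\nu;a,b)\big).\tag{3.4}$$
Its rows are indexed by the $\nu$ with $|\nu|<T$, and its $U$ columns by the pairs $(a,b)$ with $|a|\le n_1$, $|b|\le n_2$. Its entries lie in $\mathcal O_F$. Up to scaling of the rows, it is the matrix of the map
$$V_F(n_1,n_2)\to F[[t]]/(t)^T,\qquad P\mapsto P(t,\sigma_m(t)).$$

## 4. A zero estimate

In this section we embed $F$ in $\mathbb C$ and work over $\mathbb C$. Let $L_1,L_2$ be the pullbacks of $L$ to $A\times A$ by the two projections. For an abelian subvariety $H\subset A\times A$ put
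$$\deg_{n_1,n_2}H:=\big((n_1L_1+n_2L_2)^{\dim H}\cdot H\big).$$
We use the following special case of [Ph, Théorème 2.1], in which the finite set of points is $\{0\}$ and the analytic subgroup is algebraic.

**Theorem 4.1** (Philippon). *There is an integer $c_2\ge1$, depending only on the embedded variety $A$, with the following property. Let $\Gamma\subset A\times A$ be an abelian subvariety and let $R\ge0$ be an integer. Suppose that a form of bidegree $(n_1,n_2)$ does not vanish identically on $A\times A$, and that its restriction to $\Gamma$ vanishes at the origin to order at least $2gR+1$. Then there is an abelian subvariety $H\ne A\times A$ such that*
$$\binom{R+d}{d}\deg_{n_1,n_2}H\le c_2(n_1n_2)^g,\qquad d:=\dim\Gamma-\dim(\Gamma\cap H).$$

We shall apply it to $\Gamma_m:=\{(my,y):y\in A\}$. The next lemma makes the result uniform in $m$.

**Lemma 4.2.** *Assume that $n_2\le m^2$. Let $H\ne A\times A$ be an abelian subvariety and put $e:=\dim(H\cap\Gamma_m)$. Then*
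$$\deg_{n_1,n_2}H\ge4^{-g}(n_1n_2)^e.$$
*If $e=g$, then $\deg_{n_1,n_2}H\ge4^{-g}(n_1n_2)^g\,m^2/n_2$.*

*Proof.* Put $b:=\dim H$, and define $\psi:A\times A\to A$ by $\psi(x,y)=x-my$. The kernel of $\psi$ is $\Gamma_m$. So $\psi(H)$ has dimension $b-e\le g$, and the fibres of $H\to\psi(H)$ are translates of $H\cap\Gamma_m$. On $\Gamma_m$ the bundle $L_2$ is ample and $L_1\equiv m^2L_2$. Therefore
$$\big((\psi^*L)^{b-e}\cdot L_1^e\cdot H\big)=\big(L^{b-e}\cdot\psi(H)\big)\big(L_1^e\cdot(H\cap\Gamma_m)\big)\ge m^{2e}.$$
By (2.1) the class $2L_1+2m^2L_2-\psi^*L$ is the pullback of $L$ by $(x,y)\mapsto x+my$, so it is nef. With $a_i:=(L_1^{b-i}\cdot L_2^i\cdot H)\in\mathbb Z_{\ge0}$ we obtain
$$m^{2e}\le2^{b-e}\sum_{i=0}^{b-e}\binom{b-e}{i}m^{2i}a_i .$$
Hence there is $0\le i\le b-e$ with $a_i\ge4^{-g}m^{2(e-i)}$. In particular $a_i\ge1$. Since $b-i\ge e$,
$$\deg_{n_1,n_2}H\ge a_in_1^{b-i}n_2^i\ge a_in_1^en_2^i.$$
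If $i\ge e$, this is at least $(n_1n_2)^e$. If $i<e$, it is at least
$$4^{-g}(n_1n_2)^e(m^2/n_2)^{e-i}\ge4^{-g}(n_1n_2)^e\,m^2/n_2 .$$
Both cases give the first assertion. If $e=g$, then $i\le b-g<g=e$, so the second case occurs. ∎

**Proposition 4.3.** *There is an integer $c_3\ge1$ such that, if $m^2\ge c_3n_2$, the matrix $\mathcal M(m,n_1,n_2,c_3n_1n_2)$ has rank $U$ over $F$.*

*Proof.* Put $c_3:=5g^24^gc_2$ and $R:=g4^gc_2n_1n_2+1$. Then $2gR+1\le c_3n_1n_2$.

Suppose that $P\in V_F(n_1,n_2)$ is nonzero and that $P(t,\sigma_m(t))$ vanishes to order at least $c_3n_1n_2$. The $2g$ functions $t,t'$ are local parameters on $A\times A$, so $\widetilde P$ does not vanish identically there. Near the origin $\Gamma_m$ is given by $t'=\sigma_m(t)$. Thus Theorem 4.1 applies to $\widetilde P$ and $\Gamma_m$. Let $H$ be the resulting subvariety and put $e:=\dim(H\cap\Gamma_m)$.

If $e=g$, Lemma 4.2 gives $m^2\le4^gc_2n_2$, contrary to the hypothesis. If $e<g$, put $d=g-e\geq 1$. Since $\binom{R+d}{d}\ge(R/g)^d$, Lemma 4.2 gives
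$$(R/g)^d\le4^gc_2(n_1n_2)^d.$$
Hence $R\le g4^gc_2n_1n_2$, contrary to the choice of $R$. ∎

## 5. The rank modulo a prime

**Proposition 5.1.** *Let $v\notin S$ be a prime not dividing $m$, and let $T\le Nv$. Suppose that $A_v(k_v)$ contains a subgroup $G$ killed by $m$. Then the rank of $\mathcal M(m,n_1,n_2,T)$ modulo $v$ is at most*
$$\frac{(L^g)}{g!\,|G|}\,\big(n_1m^2+4n_2Nv\big)^g.$$

*Proof.* Put $q:=Nv$. Let $\varphi$ be the Frobenius endomorphism of $A_v$, which raises the coordinates to the $q$-th power.

**Step 1.** Since $m$ is a unit at $v$, the rank in question is that of the map
$$V_{k_v}(n_1,n_2)\to k_v[[t]]/(t)^T,\qquad P\mapsto P(t,\sigma_m(t)).$$
The substitution $t\mapsto[m](t)$ is an automorphism of the target. So this is also the rank of $P\mapsto P([m](t),t)$.

In the formal group, $\varphi(t)=(t_1^q,\dots,t_g^q)$. Since $\Phi(t,0)=t$, the series $(1-\varphi)(t)$ is congruent to $t$ modulo $(t)^q$. As $T\le q$, it remains to bound the rank of
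$$P\mapsto P\big([m](t),(1-\varphi)(t)\big)\bmod (t)^T.\tag{5.2}$$

**Step 2.** Let $\eta:A_v\to B:=A_v/G$ be the quotient isogeny, of degree $|G|$. Both $[m]$ and $1-\varphi$ kill $G$. Hence there are isogenies $\alpha,\beta:B\to A_v$ over $k_v$ with
$$[m]=\alpha\circ\eta,\qquad 1-\varphi=\beta\circ\eta .$$
Put $M:=\alpha^*L^{\otimes n_1}\otimes\beta^*L^{\otimes n_2}$. This bundle is ample, and $s_P:=(\alpha,\beta)^*\widetilde P$ is a section of it which depends linearly on $P$. The series in (5.2) is the expansion at the origin of the function
$$\frac{\eta^*s_P}{([m]^*X_0)^{n_1}\,((1-\varphi)^*X_0)^{n_2}},$$
whose denominator does not vanish there. So the map (5.2) factors through $H^0(B,M)$.

**Step 3.** We have $\varphi^*L\cong L^{\otimes q}$. By (2.1),
$$(1-\varphi)^*L+(1+\varphi)^*L\equiv(2+2q)L.$$
Hence $4qL-(1-\varphi)^*L$ is nef. Since $\eta^*M\equiv n_1m^2L+n_2(1-\varphi)^*L$, formula (2.2) gives
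$$\dim H^0(B,M)=\frac{((\eta^*M)^g)}{g!\,|G|}\le\frac{(L^g)}{g!\,|G|}(n_1m^2+4n_2q)^g.\qquad∎$$

## 6. A Brun–Titchmarsh inequality for invariant factors

**Proposition 6.1.** *There are constants $m_0\ge2$ and $c_4$ with the following property. Let $1\le j\le g$, $m\ge m_0$ and $x>0$. Let $\Sigma$ be the set of primes $v\notin S$ with $x/2<Nv\le x$ and $m\mid d_j(v)$. Then*
$$\sum_{v\in\Sigma}\log Nv\le c_4\,x\,m^{-\kappa_j}\log m .$$

*Proof.* We may assume that $\Sigma$ is nonempty. Put $r:=2g+1-j$. Then $g<r\le2g$ and $\kappa_j=2r/g-2\ge2/g$. By Lemma 2.3, no prime of $\Sigma$ divides $m$, and $m^{r/g}\le4x$.

**Step 1. The parameters.** Fix $c_5\ge5$ with $c_5^g\ge2\cdot5^g\,g!\,(L^g)$. Put
$$n_2:=\lceil c_5m^{2-r/g}\rceil,\qquad n_1:=\lceil n_2x/m^2\rceil,\qquad T:=c_3n_1n_2 .$$
We have $c_5m^{2-r/g}\ge1$ and $n_2x/m^2\ge c_5xm^{-r/g}\ge1$. Hence
$$n_2\le2c_5m^{2-r/g}\le2c_5m,\qquad n_1\le2n_2x/m^2,$$
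and so
$$T\le2c_3n_2^2x/m^2\le8c_3c_5^2\,x\,m^{-\kappa_j}.\tag{6.2}$$
Choose $m_0\ge2c_3c_5$ with $8c_3c_5^2m_0^{-2/g}\le1/2$. For $m\ge m_0$ we then have $m^2\ge c_3n_2$ and $T\le x/2$.

By Proposition 4.3, the matrix $\mathcal M=\mathcal M(m,n_1,n_2,T)$ has a $U\times U$ submatrix whose determinant $\Delta\in\mathcal O_F$ is nonzero.

**Step 2. Divisibility of $\Delta$.** Let $v\in\Sigma$. Then $T<Nv$, and Proposition 5.1 applies with $G\cong(\mathbb Z/m)^r$. Note that $n_2Nv\le n_2x\le n_1m^2$ and $m^{2g-r}\le(n_2/c_5)^g$. So the rank of $\mathcal M$ modulo $v$ is at most
$$\frac{(L^g)}{g!}\,5^gn_1^g\,m^{2g-r}\le\frac{5^g(L^g)}{g!\,c_5^g}(n_1n_2)^g\le\frac{(n_1n_2)^g}{2(g!)^2}\le\frac U2,$$
where the last step uses (3.3). The same bound holds for the submatrix. Hence at least $U/2$ diagonal entries of its Smith normal form over the local ring at $v$ are nonunits, and $\mathrm{ord}_v\Delta\ge U/2$. It follows that
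$$\frac U2\sum_{v\in\Sigma}\log Nv\le\log|N_{F/\mathbb Q}\Delta|.\tag{6.3}$$

**Step 3. The size of $\Delta$.** By Lemma 3.2, every conjugate of every entry of $\mathcal M$ has absolute value at most $(c_1m^2)^T$. So every conjugate of $\Delta$ has absolute value at most $U^U(c_1m^2)^{TU}$. By (3.3), $\log U\le g\log(4T)\le2gT$. Combining these estimates with (6.3), we get
$$\sum_{v\in\Sigma}\log Nv\le2[F:\mathbb Q]\,T\,\big(2g+\log(c_1m^2)\big).$$
The proposition now follows from (6.2). ∎

**Theorem 6.4.** *There is a constant $C$, depending only on $A/F$, such that for all $1\le j\le g$, $m\ge1$ and $x\ge2$,*
$$\pi_j(x;m)\le C\,\frac{\log2m}{m^{\kappa_j}}\cdot\frac x{\log x}.$$

*Proof.* Let $\theta(x)$ be the sum of $\log Nv$ over the primes counted by $\pi_j(x;m)$. Enlarge $m_0$ so that it exceeds $|A_v(k_v)|$ for every $v\in S$ of good reduction.

If $m\ge m_0$, no prime of $S$ is counted, and we sum the bound of Proposition 6.1 over $x,x/2,x/4,\dots$. If $m<m_0$, we use Chebyshev's estimate $\sum_{Nv\le x}\log Nv=O(x)$. In both cases
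$$\theta(x)\le c_6\,x\,m^{-\kappa_j}\log2m\qquad\text{for all }x>0 .$$
By partial summation,
$$\pi_j(x;m)=\frac{\theta(x)}{\log x}+\int_2^x\frac{\theta(y)}{y\log^2y}\,dy .$$
Since $\int_2^x(\log y)^{-2}dy=O(x/\log x)$, the theorem follows. ∎

Kowalski's splitting problem [Ko, Problem 3.1] concerns the sum of the numbers $d_1(v)$ for an elliptic curve. We obtain the following bound in every dimension.

**Corollary 6.5.** *We have $\sum_{Nv\le x}d_1(v)=O(x\log x)$.*

*Proof.* Let $\phi$ be Euler's function. By Lemma 2.3(2), the sum equals $\sum_{m\le2\sqrt x}\phi(m)\pi_1(x;m)$. Apply Theorem 6.4 with $\kappa_1=2$. ∎

## 7. The distribution of invariant factors

In this section $1\le j\le(g+1)/2$. This is exactly the range in which $\kappa_j>1$.

**Theorem 7.1.** *Let $f(n)=\sum_{m\mid n}h(m)$, and assume that*
$$\sum_{m=1}^\infty|h(m)|\,m^{-\kappa_j}\log2m<\infty.\tag{7.2}$$
*Then $\sum_mh(m)\delta_j(m)$ converges absolutely and*
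$$\lim_{x\to\infty}\frac{\log x}x\sum_{Nv\le x}f(d_j(v))=\sum_{m=1}^\infty h(m)\delta_j(m).$$
*Condition (7.2) holds if $f(n)=O(n^s)$ with $0\le s<\kappa_j-1$.*

*Proof.* We have
$$\frac{\log x}x\sum_{Nv\le x}f(d_j(v))=\sum_{m=1}^\infty h(m)\,\frac{\pi_j(x;m)\log x}{x}.$$
By Lemma 2.3(3), the $m$-th term tends to $h(m)\delta_j(m)$. By Theorem 6.4, its absolute value is at most $C|h(m)|m^{-\kappa_j}\log2m$ for all $x\ge2$. Dominated convergence gives both the absolute convergence and the limit.

If $f(n)=O(n^s)$ with $s\ge 0$, Möbius inversion gives $h(m)=O(m^{s+\varepsilon})$ for every $\varepsilon>0$. This implies (7.2) when $s<\kappa_j-1$. ∎

**Corollary 7.3** (the Titchmarsh divisor problem). *For every abelian variety $A/F$ of positive dimension,*
$$\sum_{Nv\le x}\tau_A(v)\sim\Big(\sum_{m=1}^\infty\frac1{[F(A[m]):F]}\Big)\frac x{\log x}.$$

*Proof.* If $v$ splits completely in $F(A[m])$, then $A[m]\subset A(F_v)$. The torsion subgroup of $A(F_v)$ is finite, so $\tau_A(v)$ is finite for every $v$. We may therefore discard finitely many primes.

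Fix a polarization of $A$ over $F$. Let $v$ lie over an odd prime $p$ which is unramified in $F$ and does not divide the degree of the polarization. The Weil pairing shows that $F(A[p])$ contains the $p$-th roots of unity, so $v$ ramifies in $F(A[m])$ whenever $p\mid m$. For $p\nmid m$, the prime $v$ splits completely in $F(A[m])$ if and only if $m\mid d_1(v)$. Since $p\nmid d_1(v)$, we conclude that $\tau_A(v)$ is the number of divisors of $d_1(v)$. Apply Theorem 7.1 with $j=1$ and $h=1$. ∎

**Corollary 7.4.** *For every $d\ge1$, the primes with $d_j(v)=d$ have natural density $\sum_{m\ge1}\mu(m)\delta_j(dm)$. These densities sum to $1$.*

*Proof.* Apply Theorem 7.1 with $h(dm)=\mu(m)$, and with $h(n)=0$ when $d\nmid n$. Then $f$ is the characteristic function of $\{d\}$.

By Theorem 6.4, the primes with $d_j(v)>y$ have upper density at most $C\sum_{m>y}m^{-\kappa_j}\log2m$. This tends to $0$ as $y\to\infty$, which gives the last assertion. ∎

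**Corollary 7.5.** *Let $\lfloor3g/2\rfloor\le e<2g$. The primes $v$ for which $A_v(k_v)$ can be generated by $e$ elements have natural density $\sum_{m\ge1}\mu(m)\delta_{2g-e}(m)$.*

*Proof.* The condition on $v$ is that $d_{2g-e}(v)=1$, and $1\le2g-e\le(g+1)/2$. Apply Corollary 7.4 with $d=1$. ∎

This completes the proof of Theorem A.

## 8. Remarks on the exponents

**Proposition 8.1.** *Let $E/F$ be an elliptic curve with CM defined over $F$, and let $A=E^g$. Then the exponent $\kappa_1=2$ in Theorem B cannot be increased, and*
$$\frac{\log x}{x}\sum_{Nv\le x}d_1(v)\longrightarrow\infty .$$
*In particular, Theorem A does not extend to $j=1$, $s=1$.*

*Proof.* Put $\mathcal R:=\mathrm{End}_F(E)$. The Galois group acts $\mathcal R$-linearly on $E[m]\cong\mathcal R/m\mathcal R$. Hence $[F(A[m]):F]\le m^2$, that is, $\delta_1(m)\ge m^{-2}$. By Lemma 2.3(3) this proves the first claim. It also shows that for every $y$,
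$$\liminf_{x\to\infty}\frac{\log x}x\sum_{Nv\le x}d_1(v)\ge\sum_{m\le y}\frac{\phi(m)}{m^2}.$$
The right side is unbounded as $y\to\infty$. ∎

**Remark 8.2.** For an abelian variety with large Galois image, the expected size of $\pi_1(x;m)$ is much smaller than the bound of Theorem B. Thus we do not settle Kowalski's Brun–Titchmarsh problem in its sharp form. Nor does the argument give the distribution of $d_j(v)$ for $j>(g+1)/2$. In particular, it does not determine the density of primes of cyclic reduction when $g\ge2$.
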